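\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem*{Conj}{Splitting conjecture}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathfrak h}\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fo}{\mathfrak o}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\varepsilon}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\ch}{ch}

\title{Beauville's splitting conjecture for fourfolds\\ of generalized Kummer deformation type}
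\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every projective irreducible holomorphic symplectic fourfold of generalized Kummer deformation type has a multiplicative Chow--K\"unneth decomposition. This is the motivic form of Beauville's splitting conjecture, for a whole deformation type. A corollary is O'Grady's conjecture on the modified diagonal for these fourfolds. The proof maps the product of the fourfold with an Abelian fourfold to a variety of $K3^{[7]}$-type. The image has dimension one more than half, and the hard Lefschetz theorem on the target yields relations modulo rational equivalence on the source.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Let $X$ be a smooth complex projective variety. A Chow--K\"unneth decomposition is a decomposition $\h(X)=\bigoplus_i\h^i$ of its Chow motive in which $\h^i$ has cohomology $H^i(X)$. It is \emph{multiplicative} if the intersection product maps $\h^i\otimes\h^j$ to $\h^{i+j}$. The groups $\CH^p(X)_{(s)}:=\CH^p(\h^{2p-s})$ then make the Chow ring a bigraded ring. Beauville \cite{B} predicted such a splitting for irreducible holomorphic symplectic manifolds (IHSMs), and Shen and Vial \cite{SV} gave it the following form.

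\begin{Conj}
Every projective IHSM has a multiplicative Chow--K\"unneth decomposition.
\end{Conj}

We prove the conjecture for one of the two known deformation types in dimension four.

\begin{Th}\label{main}
Every projective fourfold $Y$ of generalized Kummer deformation type has a self-dual multiplicative Chow--K\"unneth decomposition for which the Chern classes of $Y$ lie in $\CH^*(Y)_{(0)}$.
\end{Th}

The group $\Gamma\cong(\Z/3)^4$ acts on every such $Y$ (subsection \ref{kummer}). For a point $o\in Y$ and $\emptyset\ne I\subset\{1,\dots,5\}$, let $\Delta_I\subset Y^5$ be the locus where the coordinates in $I$ agree and the others equal $o$. The following was conjectured by O'Grady \cite{OG}.

\begin{Cor}\label{modified}
If $o$ is fixed by a nontrivial element of $\Gamma$, then $\sum_I(-1)^{|I|}\Delta_I=0$ in $\CH_4(Y^5)$.
\end{Cor}

Cycles on varieties of generalized Kummer type are now well understood modulo homological equivalence. Foster \cite{F} proved the Lefschetz standard conjecture (LSC) in a range of degrees, and in all degrees in dimension $2n$ with $n+1$ prime. The remaining degrees follow from the equivalences of Donovan--Wang--Zhang \cite{DWZ}, and the Hodge conjecture was proved by Floccari--Fu \cite{FF} and Wen--Wen \cite{WW}.

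Modulo rational equivalence much less is known. The splitting conjecture holds for $K3$ surfaces \cite{BV}, their Hilbert schemes \cite{Vi}, and the generalized Kummer varieties of Abelian surfaces \cite{FTV}. The last two classes fill only countably many divisors in moduli. The conjecture also holds for some locally complete families with explicit projective models, such as varieties of lines on cubic fourfolds \cite{SV,FLV}. Theorem \ref{main} needs no projective model and no assumption on the polarization or the Picard number.

The strategy is as follows. Following Markman \cite{M1} and Foster, we realize $Y$ as the Albanese fiber of a deformation $M=(Y\times T)/\Gamma$ of the moduli space $A^{[3]}\times\widehat A$, where $A$ is an Abelian surface and $T$ an Abelian fourfold. The assignment $E\mapsto E\oplus(-1)^*E$ deforms to a rational map from $M$ to a variety $X$ of $K3^{[7]}$-type and Picard number $17$. On $X$ there is a divisor class $e$ which satisfies hard Lefschetz and pulls back to zero wherever the map is defined. Products of degree $16$ on $X$ are divisible by $e$, so they vanish on that open part of $M$. Expanding these relations in the motive of $T$ shows that products of degree greater than $8$ vanish on $Y$. A second map, to a variety of $K3^{[3]}$-type, controls the part of $\h(Y)$ on which $\Gamma$ acts nontrivially.

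Several ingredients are borrowed. I learned the idea of deforming $D^b(A)$ as an equivariant category of $K3$ surfaces from announced work of Bayer, Perry, Pertusi and Zhao; see also \cite{BO}. The use of Orlov's equivalence is Markman's \cite{M1}, and the passage from his formula for the diagonal \cite{M2} to Chow motives is B\"ulles's \cite{Bu}. Deforming a locally free Fourier--Mukai kernel follows Markman and \cite{DWZ}. We do not prove the conjecture in dimension greater than four: section \ref{results} uses the small size of the cohomology ring of $Y$.

Section \ref{background} collects the motivic formalism, a result on varieties of $K3^{[m]}$-type, and the construction of $M$. Section \ref{corr} produces the relations. Section \ref{results} proves the main results.

\section{Conventions}

\begin{enumerate}
\item \textbf{Coefficients.} Chow groups, cohomology and motives have rational coefficients, and $\CH^p(X)=\Hom(\one(-p),\h(X))$. Degree means cohomological degree.
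\item \textbf{Abelian varieties.} We use the decomposition $\h(T)=\bigoplus\h^i(T)$ of \cite{DM,Ku}. It is multiplicative and satisfies hard Lefschetz. Torsion translations act trivially on it, and the class of a torsion point lies in the top summand.
\item \textbf{Moduli spaces.} We write $\theta_v$ for the Mukai homomorphism from $v^\perp$ to the second cohomology of a moduli space of objects of class $v$. Universal families may be twisted. Their Chern characters are computed on a $\mu_r$-gerbe, and are well defined up to the exponential of a divisor class.
\item \textbf{Specialization.} Consider a smooth projective family over an irreducible base. Suppose that on powers of a geometric generic fiber there are cycles with prescribed cohomology classes satisfying prescribed identities. Then the same holds for every fiber, by spreading out and specializing the cycles. This applies to Theorem \ref{main}, to Corollary \ref{modified}, and to finite-dimensionality in the sense of Kimura \cite{Ki}.
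\end{enumerate}

\section{Background and preliminary results}\label{background}

\subsection{Fourfolds of generalized Kummer type}\label{kummer}

Let $K_2(A)\subset A^{[3]}$ be the generalized Kummer fourfold of $A$, and let $Y$ be a deformation of it. We use the following facts from \cite{HT}.

The automorphisms of $Y$ acting trivially on $H^2(Y)$ form a group $\Gamma\rtimes\langle\e\rangle$, which deforms with $Y$. On $K_2(A)$, $\Gamma=A[3]$ and $\e=(-1)^*$. The spaces $H^2(Y)$ and $H^3(Y)$ have dimensions $7$ and $8$, they generate the algebra $H^*(Y)^\Gamma$, and $\e=-1$ on $H^3(Y)$. We have $H^4(Y)^\Gamma=\mathrm{Sym}^2H^2(Y)$. Each nontrivial character of $\Gamma$ occurs once in $H^*(Y,\C)$, in degree $4$, in the span of the algebraic classes. Fujiki's relation is $\int a^4=9q(a)^2$.

Each $\gamma\neq1$ in $\Gamma$ has $27$ fixed points. They are permuted transitively by $\Gamma$, and one of them is fixed by $\e$. On $K_2(A)$ they are the cosets of $\langle\gamma\rangle$ in $A[3]$.

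\subsection{Finite-dimensional motives as modules}\label{modules}

Let $\mathcal M$ be the pseudo-abelian rigid tensor category generated by finitely many varieties which have finite-dimensional motives and satisfy the LSC. Modulo numerical equivalence, cohomology identifies $\mathcal M$ with the representations of a reductive group $G$, with parity given by degree. The quotient functor has a tensor section $s$ \cite{AK,OS}. Following O'Sullivan \cite{OS}, put
\[
\cH(N):=\bigoplus_{V\text{ simple}}\Hom(sV,N)\otimes_{\mathrm{End}(V)}V,\qquad R:=\cH(\one).
\]
Then $R$ is a supercommutative algebra with a $G$-action. The summands with $V\ne\one$ form an ideal $\m$, and $R/\m=\Q$. The functor $\cH$ is a tensor equivalence from $\mathcal M$ to the category of $G$-equivariant $R$-modules isomorphic to $R\otimes V$ for some representation $V$. Moreover $\cH(N)/\m\cH(N)=H^*(N)$. Chow classes are the elements on which $G$ acts by the corresponding power of the Tate character.

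Homologically trivial endomorphisms in $\mathcal M$ are nilpotent \cite{Ki}. Hence an equivariant map of such modules is an isomorphism, or is split injective, as soon as it is so modulo $\m$. We also have a Nakayama lemma.

\begin{Lem}\label{nak}
A finitely generated $G$-equivariant $R$-module $L$ with $\m L=L$ is zero.
\end{Lem}
\begin{proof}
Choose an equivariant surjection $\pi:R\otimes V\to L$. Since $\m\otimes V\to L$ is surjective and $G$ is reductive, there is an equivariant endomorphism $\phi\equiv0\pmod\m$ of $R\otimes V$ with $\pi\phi=\pi$. It is nilpotent, so $\pi=0$.
\end{proof}

\subsection{Products above the middle degree in $K3^{[m]}$-type}

\begin{Prop}\label{K3m}
Let $X$ be projective of $K3^{[m]}$-type, with $3\le m\le7$ and Picard number at least $4$. Let $U\subset\NS(X)$ be a unimodular hyperbolic plane, and let $e\in U$ satisfy $q(e)\ne0$. There is $p\in\mathrm{End}(\h(X))$, inducing the projection onto $H^2(X)$, such that for $i=0,1,2$ the morphism
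\[
\h(X)^{\otimes(m+1-2i)}(-2i)\to\h(X),\qquad \textstyle\bigotimes_jx_j\mapsto c_2(X)^i\prod_jp(x_j),
\]
factors through multiplication by $e$.
\end{Prop}

\begin{proof}
\emph{Step 1: reduction to compactified Jacobians.} Since the ample cone is open, there is a primitive $l\in U^\perp\cap\NS(X)$, with $-q(l)$ arbitrarily large, such that $U\oplus\Z l$ contains an ample class. By specialization we may assume $\NS(X)=U\oplus\Z l$.

Write $H^2(X,\Z)=w^\perp$ in Markman's extended Mukai lattice \cite[\S9]{M3}. The complement of $U$ in that lattice is the Hodge structure of a $K3$ surface $S$, on which $w$ becomes a primitive class $D$ of square $2m-2$. We may take $D$ nef. The lattice $\Z D\oplus\Z l$ has index at most $2m-2$ in $\NS(S)$. A component of a member of $|D|$ has class $aD+bl$ with $0\le a\le1$ and square at least $-2$. Thus $b=0$, and all members of $|D|$ are integral.

By \cite[Corollary 9.9]{M3}, $X$ is birational to the moduli space $J$ of sheaves on $S$ of class $(0,D,\chi)$, for any $\chi$ divisible by $D^2$. Birational IHSMs have isomorphic Chow motives, compatibly with products and Chern classes (\cite{Ri}; see also \cite{FTV}). So we may assume $X=J$.

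\emph{Step 2: integrals are tautological.} Call a class on $S^k$ tautological if it is a polynomial in divisors and diagonals. For $k\le41$, a homologically trivial tautological class is zero \cite[Proposition 2.2]{Vo}, because the transcendental lattice $T_S$ has rank $20$. Normalize the universal Chern character on $J\times S$ so that the Mukai homomorphism kills $(0,D,\chi)$. Call a class on $J\times S^k$ tautological if it is obtained from this Chern character and tautological classes on powers of $S$ by sums, products, and pullback and pushforward along factors $S$. Divisors and Chern classes of $J$ are tautological.

We claim that $\int_J$ takes tautological classes to tautological classes. Let $\mathcal C\to|D|$ be the universal curve. For suitable large $n$, the Abel map $\mathcal C^{[n]}\to J$, $(C,Z)\mapsto I_{Z/C}$, is a bundle of projective spaces. So $\int_J$ is proportional to the integral over $\mathcal C^{[n]}$ against a power of an ample class of $S^{[n]}\times|D|$. Now $\mathcal C^{[n]}$ is the zero locus of a regular section of $\cO(D)^{[n]}\boxtimes\cO(1)$, and the pullback of the normalized Chern character is expressed through the universal ideal sheaf. The claim thus follows from the same statement for $S^{[n]}$, which is \cite[Proposition 2.6]{Vo}.

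\emph{Step 3: divisibility.} By \cite{M2,Bu}, $\Delta_J$ is the $2m$-th Chern class of minus the relative $\RHom$ complex. By Riemann--Roch there are therefore finitely many tautological classes $a_r,b_r$ on $J\times S^{k_r}$, with $k_r\le2m$, such that every class $z$ on $J\times S^j$ satisfies
\[
z=\sum_r\int_{S^{k_r}}b_r\cdot\int_Ja_rz .
\]
By Step 2, a homologically trivial tautological $z$ vanishes if $j\le m+1$.

The ring $H^*(J)$ is the free algebra on the K\"unneth components of the universal Chern character, modulo the radical of $\int_J$. By Step 2 this radical is stable under $\mathrm O(T_S)$, so that group acts on $H^*(J)$, and tautological classes are invariant. Conversely, invariant classes on powers of $S$ are tautological by classical invariant theory. By the displayed formula, so are invariant classes on $J\times S^j$.

The universal Chern character and the divisors define a morphism $\tau$ to $\h(J)$ from the sum of the transcendental motive of $S$ and copies of $\one(-1)$. It induces an isomorphism onto $H^2(J)$. By the LSC for $J$ \cite{CM}, we can choose $p$ of the form $\tau\tau'$. The product $c_2(J)^i\prod\tau(x_j)$ is given by tautological classes $z$ on $J\times S^j$, $j\le m+1$, of degree $2m+2$ along $J$. Since $q(e)\neq0$, the map $e^2:H^{2m-2}(J)\to H^{2m+2}(J)$ is an isomorphism, and it is $\mathrm O(T_S)$-equivariant. So $z$ is homologous to $ez'$ with $z'$ tautological, and then $z=ez'$.
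\end{proof}

\subsection{A deformation of the derived category of an Abelian surface}\label{family}

Fix a connected component of the moduli space of polarized fourfolds of generalized Kummer type. The pairs $(K_2(A),h)$ are dense in it \cite{MP}. Put $v=(1,0,-3)$ and identify $H^2(K_2(A),\Z)$ with $v^\perp\subset H^{ev}(A,\Z)$ \cite{Y1}. By avoiding finitely many Noether--Lefschetz divisors, we choose $(A,h)$ so that
\begin{itemize}
\item[$(*)$] every nonzero integral algebraic class orthogonal to $v$ and $h$ has square less than $-C$.
\end{itemize}
Here $C$ is a large constant depending only on $h^2$. By \cite{Y2}, there is a $v$-generic Bridgeland stability condition $\sigma$, with central charge in the span of $v$ and $h$, whose moduli space is
\[
M_0=A^{[3]}\times\widehat A=\{I_Z\otimes P\},
\]
and $\theta_v(h)$ is ample on $M_0$.

Let $\fo=\C[[z_1,\dots,z_4]]$. A subscript $0$ denotes a closed fiber. The simple objects without negative self-extensions of a smooth proper $\fo$-linear dg category form a $\mathbb G_m$-gerbe over an algebraic space \cite{TV}, with the usual obstruction theory.

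\begin{Lem}\label{lift}
Let $W_0$ be a smooth connected projective open subspace of the closed fiber of this algebraic space. Assume that the groups $\Ext^2(E,E)$ form a trivial bundle on $W_0$, and that one object of $W_0$ lifts to all orders. Then the formal completion along $W_0$ is smooth over $\fo$. If it carries an ample line bundle, it comes from a smooth projective $\fo$-scheme with a twisted universal family.
\end{Lem}
\begin{proof}
Assume smoothness to order $k$. The local obstructions to extending the universal object to a smooth lift of order $k+1$ glue to a section of a trivial bundle on $W_0$. This section is constant and vanishes at one point, so it is zero. The last assertion follows from Grothendieck's existence theorem and the algebraization of morphisms \cite{HR}.
\end{proof}

\begin{Prop}\label{deform}
There is a smooth proper $\fo$-linear category $\cA$ with an action of $\langle\e\rangle=\Z/2$, lifting $(D^b(A),(-1)^*)$, such that:
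\begin{enumerate}
\item $M_0$ lifts to a smooth projective moduli space $M$ of objects of $\cA$;
\item $A\times\widehat A$ lifts to an Abelian scheme $T$ of autoequivalences of $\cA$;
\item $M=(Y\times T)/\Gamma$, where $Y$ is an $\e$-stable fiber of the Albanese map, and $Y/\fo$ is the universal deformation of $(K_2(A),h)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $S$ be the Kummer surface of $A$, so that $D^b(S)=D^b([A/\pm1])$ \cite{BKR}. Let $r_*:D^b(A)\to D^b(S)$ and $r^*$ be the induction and forgetful functors, and let $\iota$ be the twist by the sign character. Then $D^b(A)$ is the $\iota$-equivariant category of $D^b(S)$. On even cohomology, $r^*r_*=2$ and $r_*r^*=1+\iota$. The condition $\sigma$ induces a stability condition $\tilde\sigma$ in the distinguished component for $S$ \cite[\S3.1]{MMS}.

Let $L=\langle v,h\rangle^\perp$ and $N=(r_*L)^\perp\subset\widetilde H(S,\Z)$. The lattice $N$ is algebraic of signature $(2,16)$, and its discriminant group has at most six generators. Hence $N=U\oplus N'$ \cite[Corollary 1.13.5]{Ni}. Passing to a Fourier--Mukai partner, we assume $U=H^0(S)\oplus H^4(S)$. No algebraic $(-2)$-class is orthogonal to $N$, since none is killed by the central charge of $\tilde\sigma$. So we may also assume that $N'$ contains an ample class. Let $\mathcal S/\fo$ be the universal deformation of $(S,N')$.

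Let $K$ be the kernel of $\iota$. Its Chern character remains of Hodge type on $\mathcal S\times_\fo\mathcal S$, because $\iota$ is the identity on $N^\perp$. Its semiregularity map is injective. Indeed, its composite with $HH^2(S)\cong\Ext^2(K,K)$ is contraction with $\ch(K)$ \cite{BF,Hu}, and $\ch(K)$ is a nondegenerate tensor in $H^*(S)^{\otimes2}$. So $K$ lifts by \cite{Pr}. The square of the lift is the identity because $HH^1(S)=0$. The group action lifts as well \cite{BP}, since $\fo^\times$ and $\C^\times$ have the same higher cohomology for finite groups. Let $\cA$ be the equivariant category of $\mathrm{Perf}(\mathcal S)$, and $\e$ the twist by the sign character.

(1) If $E\in M_0$ is not fixed by $\e$, then $r_*E$ is simple with class in $N$. Its obstructions vanish, being detected by the determinant. They are the images of the obstructions for $E$ under the injection $\Ext^2(E,E)\to\Ext^2(r_*E,r_*E)$. So Lemma \ref{lift} applies. The class $r_*h\in N$ comes from a perfect complex on $\mathcal S$, whose determinant line bundle lifts a multiple of $\theta_v(h)$.

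(2) Apply Lemma \ref{lift} to the category of endofunctors of $\cA$. Here $\Ext^2=HH^2(A)$, and the identity lifts. Composition makes the resulting formal scheme a group acting on $M$. It is projective because an orbit map is finite.

(3) Let $Y$ be the Albanese fiber through an $\e$-fixed section meeting $K_2(A)$. The description of $M$ holds because it holds on the closed fiber. The second Chern character of the universal family on $\mathcal S\times Y$ gives a horizontal filtered map from $N^\perp\otimes\fo\subset H^2_{dR}(\mathcal S/\fo)$ to $H^2_{dR}(Y/\fo)$. At the closed point it is $\pm\theta_v\circ r^*$, an isomorphism onto $h^\perp$. So it identifies the two period maps, and the local Torelli theorem concludes the proof.
\end{proof}

From now on, $Y$, $M$ and $T$ also denote the geometric generic fibers, viewed as complex varieties. Then $Y$ has Picard number one. Statements about their cohomology may be checked on the closed fiber.

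\subsection{Finite-dimensionality}

\begin{Prop}\label{finite}
Every projective fourfold of generalized Kummer type has a finite-dimensional motive.
\end{Prop}

\begin{proof}
\emph{Step 1: the invariant part.} By specialization it suffices to treat the above $Y$. Consider the complex $\RHom(\cE_1,\cE_2)$ on $M\times_\fo M$, where $\cE$ is the universal family. Its second cohomology sheaf surjects onto a line bundle on the diagonal. This map is an isomorphism on the closed fiber, hence everywhere. By Serre duality, the complex is a shifted vector bundle of rank $6$ away from the diagonal. So $c_8(-\RHom(\cE_1,\cE_2))$ is a multiple of $\Delta_M$, and the multiple is $1$ by \cite{M2} applied to the closed fiber.

Fix $F\in M(\fo)$. For $E\in M$, let $\mathcal G_E$ be the twisted complex on $T$ whose fiber at $t$ is the complex of morphisms from the functor $t$ to the functor $\RHom(F,-)\otimes E$. There is a natural map of complexes on $M\times_\fo M$,
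\[
\RHom(E,E')\otimes\RHom(F,F)\longrightarrow\RHom_T(\mathcal G_E,\mathcal G_{E'}).
\]
On the closed fiber it is an isomorphism, by Orlov's equivalence $D^b(A\times A)\cong D^b(A\times\widehat A)$ \cite{Or}. Hence it is an isomorphism. As $\chi(F,F)=-6$, Riemann--Roch shows that the Chern character of $\RHom(\cE_1,\cE_2)$ factors through twists of $\h(T)$. So $\Delta_M$ factors through a sum of twists of motives $\h(T^k)$. Thus $\h(M)=\h(Y)^\Gamma\otimes\h(T)$ is finite-dimensional, and so is $\h(Y)^\Gamma$.

\emph{Step 2: a duality.} Put $Y_0=K_2(A)$, $Y_0'=K_2(\widehat A)$ and $\Gamma'=\widehat A[3]$. The dual of $\ker(A^3\to A)$ is $\ker(\widehat A^3\to\widehat A)/\Gamma'$. The $\mathfrak S_3$-equivariant Fourier transform and \cite{BKR} therefore give an equivalence
\[
D^b(Y_0)\cong D^b([Y'_0/\Gamma'])
\]
(compare \cite{Ma}). Its kernel $\cK$ is a vector bundle, because the Fourier transform takes sheaves of finite length to vector bundles. Its equivariant self-extension groups are $HH^i(Y_0)$, of dimensions $0$ and $7$ for $i=1,2$. The traceless part of $\Ext^2$ thus has dimension $5$.

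The locus in $\mathrm{Def}(Y_0)\times\mathrm{Def}(Y_0')$ over which $\mathbb P(\cK)$ deforms equivariantly is cut out by an analytic map to this traceless part. We claim that its differential is injective, hence bijective, on $H^1(T_{Y_0'})$. Suppose that $\xi$ acts on $\cK$ as a scalar class $\beta+\beta'$, with $\beta\in H^2(\cO_{Y_0})$ and $\beta'\in H^2(\cO_{Y_0'})$. Restriction to $Y_0\times\{y'\}$ gives $\beta=0$. Then $\xi-\beta'\in HH^2(Y_0')^{\Gamma'}$ acts trivially on the kernel of an equivalence, so $\xi=0$.

Consequently, for each small deformation $Y_1$ of $Y_0$ there are a deformation $Y_1'$ and a twisted bundle $\cK$ on $Y_1\times[Y_1'/\Gamma']$. If $Y_1$ is projective, so is $Y_1'$. Indeed, outside a finite set $Y_1'$ maps with discrete fibers to the algebraic space of simple twisted bundles on $Y_1$, so it is Moishezon as well as K\"ahler.

\emph{Step 3.} Let $\pi$ be the projection from $Y_1\times Y_1\times Y_1'$ to $Y_1\times Y_1$. The trace map
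\[
\big(R\pi_*\mathcal Hom(\cK_1,\cK_2)\big)^{\Gamma'}[4]\longrightarrow\cO_{\Delta}
\]
is an isomorphism, since it is one for $Y_0$. Compute the Chern character of the left side as the average of the traces of the elements $\gamma\in\Gamma'$. The term $\gamma=1$ factors through twists of $\h(Y_1')^{\Gamma'}$, which is finite-dimensional by Step 1. Every other $\gamma$ has isolated fixed points, so by the Lefschetz--Riemann--Roch formula its term is a sum of exterior products of cycles. Hence $\h(Y_1)$ is finite-dimensional. The projective $Y_1$ include very general members of the given polarized component, and we conclude by specialization.
\end{proof}

\section{An algebraic correspondence with a variety of $K3^{[7]}$-type}\label{corr}

\subsection{The induction map}

We use the next construction twice. Let $(\cB,\e)$ be a smooth proper $\fo$-linear category with an involution, lifting $(D^b(B),(-1)^*)$ for an Abelian surface $B$. Let $v=(1,0,-k)$ with $k\in\{1,3\}$, and let $h\in v^\perp$ be an algebraic class of positive square satisfying $(*)$. We assume that the sheaves $I_Z\otimes P$ are stable for a condition $\sigma$ with central charge in the span of $v$ and $h$. We also assume that $B^{[k]}\times\widehat B$ lifts to a smooth projective moduli space $W$, together with a multiple of $\theta_v(h)$.

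Let $b:\widetilde W\to W$ be the blow-up of the fixed locus of $\e$, and put
\[
\nu_W:=-\ch_2\RHom(\cE,\e\cE)\in\CH^2(W).
\]

\begin{Prop}\label{induction}
There are a smooth projective $\fo$-scheme $X$ of $K3^{[2k+1]}$-type and an $\e$-invariant morphism $f:\widetilde W\to X$ such that, on geometric generic fibers:
\begin{enumerate}
\item $b_*f^*:H^2(X)\to H^2(W)$ has image $\theta_v(v^\perp)$, and its kernel has rank $16$ and consists of divisor classes;
\item $b_*f^*\ch_2(T_X)=\ch_2(T_W)+\nu_W$.
\end{enumerate}
\end{Prop}

\begin{proof}
The $\e$-equivariant category of $\cB$ lifts the derived category of the Kummer surface of $B$. Define $r_*,r^*,\iota,\tilde\sigma$ as before, and put $w=r_*v$. Then $w^2=4k$. The class $w$ is primitive, since it pairs to $\pm1$ with an equivariant skyscraper sheaf at the origin.

Let $u$ be the class of a stable factor of a strictly $\tilde\sigma$-semistable object of class $w$. Then $u=\lambda w+u'+u''$ with $0<\lambda<1$, where $u'\in\ker r^*$ and $u''\in r_*\langle v,h\rangle^\perp$ are algebraic with bounded denominators. As $u^2\ge-2$, condition $(*)$ gives $u''=0$. By primitivity $u'\ne0$. So a general small perturbation $\sigma'$ of $\tilde\sigma$ in the directions $\ker r^*$ is $w$-generic. By \cite{BM}, $X_0:=M_{\sigma'}(w)$ is of $K3^{[2k+1]}$-type and has an ample class $\ell$ in $\theta_w(\Q r_*h+\ker r^*)$. By Lemma \ref{lift} it lifts to a smooth formal scheme $X$.

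If $E\in W_0$ is not fixed by $\e$, then $r_*E$ is $\tilde\sigma$-stable, hence $\sigma'$-stable. If $E$ is fixed, then $r_*E=G_1\oplus G_2$, where the $G_i$ are stable of classes $w/2\pm u'$. Number them so that $G_1$ has the smaller $\sigma'$-phase. The normal space at $E$ to the fixed locus is $\Ext^1(E,E)^-=\Ext^1(G_2,G_1)$.

On $\widetilde W$, make the elementary modification of $r_*\cE$ along the exceptional divisor with quotient $G_1$. Its fiber at a normal direction is the corresponding nonsplit extension of $G_2$ by $G_1$, which is $\sigma'$-stable. This defines an $\e$-invariant morphism $f$ of formal schemes.

Away from the exceptional divisor, $f_0^*\theta_w(x)=\theta_v(r^*x)$. In particular $f_0^*$ is injective on $H^2(\cO_{X_0})$. Also $f_0^*\ell$ is a combination of $b^*\theta_v(h)$ and exceptional divisors, all of which lift. The Picard scheme of $\widetilde W$ is smooth along a component whose class lifts. So the obstructions to lifting a multiple of $\ell$ vanish, and $X$ and $f$ algebraize.

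The formula for $f_0^*$ gives the image and the rank in (1). The kernel is a Hodge substructure which does not contain the symplectic form, so it is algebraic. For (2), the fixed locus has codimension at least $4$, and outside it $f^*T_X$ has fibers
\[
\Ext^1(r_*E,r_*E)=\Ext^1(E,E)\oplus\Ext^1(E,\e E).\qedhere
\]
\end{proof}

\subsection{Relations in the motive of $Y\times T$}

By Proposition \ref{finite} and Foster's theorem \cite{F}, subsection \ref{modules} applies to $Y$ and $T$. Put $\cH=\cH(\h(Y))$ and $\Lambda=H^*(T)$, so that $\cH(\h(T))=R\otimes\Lambda$ as graded algebras. Let $\overline\Lambda=\Lambda/\Lambda^8$. Let
\[
\Theta\in\CH^2(Y\times T)\subset\cH\otimes\Lambda
\]
be the pullback of $\ch_2(T_M)+\nu_M$. For $a\in H^2(Y)=v^\perp_\Q$, the pullback of $\theta_v(a)$ to $Y\times T$ has the form $a+a_T$ with $a_T\in\Lambda^2$. The class $h_T$ is ample, so $a_T$ satisfies hard Lefschetz for general $a$.

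\begin{Prop}\label{relations}
There is a $G$-equivariant map $\alpha:H^2(Y)\to\cH^\Gamma\otimes\overline\Lambda$ with $\alpha(a)\equiv a+a_T\pmod\m$ such that, for all $a$,
\begin{equation}\label{three}
\alpha(a)^8=0,\qquad\alpha(a)^6\,\Theta=0,\qquad\alpha(a)^4\,\Theta^2=0\qquad\text{in }\cH^\Gamma\otimes\overline\Lambda.
\end{equation}
The elements $\alpha(a)$ and $\Theta$ are invariant under $(\e,-1)$.
\end{Prop}

\begin{proof}
Apply Proposition \ref{induction} to $\cA$ and $M$. Let $\rho:\h(X)\to\h(Y)\otimes\big(\h(T)/\h^8(T)\big)$ be $b_*f^*$ followed by pullback and projection. Its image is invariant under $\Gamma$ and $(\e,-1)$.

The correspondence $b_*f^*$ is multiplicative up to cycles supported on the fixed locus of $\e$. That locus lies over $2$-torsion points of the Albanese variety, so its preimage in $Y\times T$ lies over torsion points of $T$. Cycles supported there belong to $\h(Y)\otimes\h^8(T)$. Hence $\rho$ is a homomorphism of algebras.

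Since $Y$ has Picard number one, $\NS(X)$ has rank $17$, and the kernel in Proposition \ref{induction}(1) has corank one in it. The discriminant group of $\NS(X)$ has at most seven generators, so $\NS(X)$ contains a hyperbolic plane $U$ \cite{Ni}. Choose a nonzero $e\in U$ in the kernel. The kernel is negative definite, so $q(e)\ne0$. The divisor class $\rho(e)$ is homologically trivial and invariant under $(\e,-1)$, so it is zero. Thus $\rho$ kills the three products of Proposition \ref{K3m}, with $m=7$.

The LSC holds for $X$ and $Y$, so their homological motives generate a semisimple category. There is therefore a morphism $j:s(H^2(Y))\to\h(X)$ which in cohomology is a section of the surjection $H^2(X)\to H^2(Y)$. Take $\alpha=\rho pj$, and note that $\rho(c_2(X))=-\Theta$.
\end{proof}

\begin{Lem}\label{theta}
Let $\Theta_i\in H^{4-i}(Y)\otimes\Lambda^i$ be the K\"unneth components of the cohomology class of $\Theta$. Then the tensor $\Theta_1$ has rank $8$, and $\Theta_2$ has rank at least $6$.
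\end{Lem}

\begin{proof}
We work on the closed fiber. By Riemann--Roch, the difference between the Chern characters of $\RHom(\cE,\cE)$ and $\RHom(\cE,\e\cE)$ is twice the contribution of $H^{odd}(A)$ to $\int_A\ch(\cE)^\vee\ch(\cE)$. The first of the two is pulled back from $Y$. So $\Theta_1=\sum_{i=1}^8c_i\psi_i\otimes t_i$ with all $c_i\ne0$, where $t_i$ and $\psi_i$ are the K\"unneth components of $\ch(\cE)$ of degrees $1$ and $3$, taken along dual bases of $H^{odd}(A)$. The K\"unneth components of $\ch(\cE)$ generate $H^*(M_0)$ \cite{M2}. Hence the $t_i$ are a basis of $\Lambda^1$ and the $\psi_i$ are a basis of $H^3(Y)$.

For $\Theta_2$, restrict to $K_2(A)\times\widehat A$ and pull back to distinct triples $(x_1,x_2,x_3)$ with sum zero. Let $P_i$ be the Poincar\'e class in the variable $x_i$. Expanding $\RHom(I_Z\otimes P,I_{-Z}\otimes P^{-1})$ by means of $[I_Z]=[\cO]-[\cO_Z]$ gives $4\sum P_i^2$ as the component of bidegree $(2,2)$. This tensor has rank $6$.
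\end{proof}

\subsection{Orbits of fixed points}

\begin{Prop}\label{orbit}
Let $o\in Y$ be fixed by $\e$ and by some $\gamma\ne1$ in $\Gamma$. Then the restriction of $\Theta$ to $\{o\}\times T$ has no component in $\h^2(T)$.
\end{Prop}

\begin{proof}
The action of $\langle\gamma,\e\rangle\cong\mathfrak S_3$ on $D^b(A)$ lifts to $\cA$, as in Proposition \ref{deform}. Let $\cB$ be the $\gamma$-equivariant category. Its closed fiber is $D^b(B)$, where $\pi:A\to B=A/\langle\gamma\rangle$. Put $v'=(1,0,-1)$ and $h'=\pi_*h$. The sheaves $I_x\otimes P$ on $B$ are stable for the condition induced by $\sigma$, because their pullbacks lie in $M_0$.

The object $o$ has a linearization over $\fo$, so by Lemma \ref{lift} the space $B\times\widehat B$ lifts to a moduli space $W$. Forgetting the linearization is an \'etale triple cover $g$ from $W$ onto the orbit $T\cdot o\cong T/\langle\gamma\rangle$, since this holds on the closed fiber. So $W$ is projective. With an $\e$-fixed origin over $o$, it is an Abelian scheme on which $\e=-1$, and $g$ is an isogeny.

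Let $\chi$ generate the character group of $\langle\gamma\rangle$. For $E\in W$ we have
\[
\RHom_\cA(gE,\e gE)=\bigoplus_i\RHom_\cB(E,\e E\otimes\chi^i)=\bigoplus_j\RHom_\cB\big(E\otimes\chi^j,\e(E\otimes\chi^j)\big),
\]
because $\e$ inverts $\chi$. Twisting by $\chi$ is a torsion translation of $W$. Hence $g^*\nu_M=3\nu_W$. Since $T_M$ is trivial along the orbit, it suffices to show that $\nu_W$ has no component in $\h^2(W)$.

Proposition \ref{induction} applies to $\cB$ and gives a variety $X'$ of $K3^{[3]}$-type. By adjunction $\theta_{v'}(v'^\perp)=g^*\theta_v(v^\perp)$ over $\Q$, so $X'$ has Picard number $17$. Choose $e$ as in the proof of Proposition \ref{relations}, and a divisor class $D$ on $X'$ such that $H=b_*f^*D$ is ample. The class $H$ is symmetric.

By Proposition \ref{K3m}, $D^2c_2(X')$ is divisible by $e$. So $H^2\nu_W$ vanishes outside a finite set, and is therefore zero in $\CH^4(W)/\CH^4(\h^8(W))$, the finite set consisting of torsion points. Since $H^2:\h^2(W)\to\h^6(W)(2)$ is an isomorphism, the result follows.
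\end{proof}

\section{The main results}\label{results}

\subsection{Vanishing above the top degree}

Identify $a\in H^2(Y)$ with the $\Lambda^0$-component of $\alpha(a)$, and let $V\subset\cH^\Gamma$ be the free module spanned by these elements. It is fixed by $\e$. Lift $H^3(Y)$ equivariantly to a free module $\Psi\subset\cH^\Gamma$ on which $\e=-1$. By Lemma \ref{nak}, $V$ and $\Psi$ generate the $R$-algebra $\cH^\Gamma$. Give them degrees $2$ and $3$, and let $F^k$ be the ideal spanned by the monomials of degree at least $k$. The trace $\int:\cH\to R$ defines a perfect pairing on $\cH^\Gamma$.

Choose an equivariant graded section of the surjection from the free algebra on $H^2(Y)\oplus H^3(Y)$ to $H^*(Y)^\Gamma$. It gives a decomposition into free modules
\[
\cH^\Gamma=\bigoplus_iB^i,\qquad B^i\subset F^i,\qquad B^0=R,\quad B^2=V,\quad B^3=\Psi,\quad B^4=\mathrm{Sym}^2V.
\]
Put $\fa=\int F^9$. This is a finitely generated $G$-stable ideal contained in $\m$. The pairing between $B^{<k}$ and $B^{\ge9-k}$ is perfect, because it is so modulo $\m$. Hence
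\begin{equation}\label{FB}
F^k\subset B^{\ge k}+\fa B^{<k}.
\end{equation}

\begin{Prop}\label{top}
$F^9=0$, and $F^k=B^{\ge k}$ for all $k$. Moreover $\Theta\in\sum_iF^{4-i}\otimes\Lambda^i$.
\end{Prop}

\begin{proof}
We show that $\fa\subset\m\fa$. Put $I=\m\fa\cH^\Gamma$, so that $\m F^9\subset I$ by (\ref{FB}). Put $F^k_{tot}=\sum_iF^{k-i}\otimes\overline\Lambda{}^i$. The $\e$-anti-invariant part of $\cH^\Gamma$ lies in $F^3$. By invariance under $(\e,-1)$, it follows that
\[
\alpha(a)\in a+a_T+\m F^2_{tot}.
\]
The $\Lambda^6$-component of an element of $\m F^{16}_{tot}$ lies in $I\otimes\Lambda^6$. We examine this component in each relation of (\ref{three}).

\emph{Step 1.} The first relation gives $56\,a^5\otimes a_T^3\in I\otimes\Lambda^6$. So $a^5\in I$ for general $a$, and $V^5\subset I$ by polarization.

\emph{Step 2.} By parity we can write
\[
\Theta=c_0+c+\kappa+\Theta',\qquad c_0\in\m,\quad c\in\m V,\quad\kappa\in\m\otimes\Lambda^2,\quad\Theta'\in F^4_{tot}.
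\]
Modulo $\m F^4_{tot}$ we have $\Theta'=\Theta_0+\Theta_1+\Theta_2+\Theta_4$, where $\Theta_i$ is lifted to $B^{4-i}\otimes\Lambda^i$. Let $\fb$ be the $G$-stable ideal generated by the coefficients of $c_0$, $c$ and $\kappa$.

The $\Lambda^6$-component of $\alpha(a)^6\Theta'$ has coefficients in $V^5+I=I$. Apply any linear form on $(\fb+\m\fa)/(\m\fb+\m\fa)$ to the second relation. Denote the resulting values again by $c_0\in\Q$, $c\in H^2(Y)$ and $\kappa\in\Lambda^2$. They satisfy
\[
20\,a^3(c_0+c)\otimes a_T^3+15\,a^4\otimes a_T^2\kappa=0\qquad\text{in }H^*(Y)\otimes\Lambda^6 .
\]
So $c_0=0$. Cancelling $a_T^2$ for general $a$ and using Fujiki's relation gives the polynomial identity
\[
4q(a,c)\,a_T+3q(a)\,\kappa=0.
\]
The quadric $q=0$ is irreducible and lies in no hyperplane, so $c=0$, and then $\kappa=0$. Thus $\fb\subset\m\fb+\m\fa$, and Lemma \ref{nak} gives $\fb\subset\m\fa$.

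\emph{Step 3.} By Steps 1 and 2, the third relation gives $6\,a^2a_T^2\,\Theta_1^2\in I\otimes\Lambda^6$. By Lemma \ref{theta}, $\Theta_1^2=\pm\sum\psi_i\psi_j\otimes t_it_j$ for some bases $\psi_i$ of $\Psi$ and $t_i$ of $\Lambda^1$. For general $a$, multiplication by $a_T^2$ is injective on $\Lambda^2$. Hence $V^2\Psi^2\subset I$.

\emph{Step 4.} The space $H^6(Y)$ is spanned by products of three classes of degree $2$. So for $x\in\Psi^2$ there is $y\in V^3$ with $x-y\in F^6\cap\m\cH^\Gamma$. By (\ref{FB}) there is $z\in\m F^6$ with $x-y-z\in\fa\cH^\Gamma$. Multiplying two such elements gives
\[
\Psi^4\subset V^3\Psi^2+V^6+\m F^{12}+\fa^2\cH^\Gamma\subset I.
\]

\emph{Conclusion.} A monomial with an odd number of factors from $\Psi$ has trace zero, because $\e$ preserves the trace. Every other monomial of degree at least $9$ is divisible by an element of $V^5$, $V^2\Psi^2$ or $\Psi^4$. So $\fa\subset\m\fa$, and $\fa=0$ by Lemma \ref{nak}. Then $\fb=0$, and the proposition follows from (\ref{FB}).
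\end{proof}

\subsection{The non-invariant part}

Write $\cH=\cH^\Gamma\oplus Z$. After adjoining a cube root of unity to the coefficients, $Z=\bigoplus_{\chi\ne1}Z_\chi$, and each $Z_\chi$ corresponds to a Lefschetz motive $\one(-2)$.

\begin{Prop}\label{twisted}
We have $F^1Z=0$ and $Z\cdot Z\subset F^8$. Restriction to a fixed point of a nontrivial element of $\Gamma$ kills $F^1$.
\end{Prop}

\begin{proof}
For the last assertion we may translate by $\Gamma$, and so take the point $o$ of Proposition \ref{orbit}. Restriction to $o$ is an algebra homomorphism $o^*:\cH\to R$. It kills $\Psi$ because $\e$ fixes $o$. It kills $h\in V$, which is a divisor class.

Let $\mathfrak c=o^*(F^1)$. By Proposition \ref{top}, the $\Lambda^2$-component of $\Theta$ equals $\Theta_2$ modulo $\m F^2\otimes\Lambda^2$. By Proposition \ref{orbit} it is killed by $o^*$. So $o^*\Theta_2\in\m\mathfrak c\otimes\Lambda^2$. The first factors of the Hodge class $\Theta_2$ span a Hodge substructure of $H^2(Y)$ of dimension at least $6$, which must contain $h^\perp$. Hence $\mathfrak c=\m\mathfrak c$, and $\mathfrak c=0$.

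Let $x\in F^1$. It acts on the rank one module $Z_\chi$ by some $\xi_\chi\in R$. It raises the filtration of $\cH^\Gamma$, so its supertrace there is zero. For $\gamma\ne1$, the Lefschetz trace formula for $\gamma^*$ composed with multiplication by $x$ gives
\[
\sum_{\chi\ne1}\chi(\gamma)\,\xi_\chi=\sum_{\gamma(y)=y}y^*x=0.
\]
Put $\xi_1=0$. The Fourier transform of $\chi\mapsto\xi_\chi$ is then supported at $\gamma=1$. So this function is constant, and hence zero. Thus $F^1Z=0$.

If $\chi\chi'\ne1$, the product $Z_\chi\otimes Z_{\chi'}\to Z_{\chi\chi'}$ lies in $\Hom(\one(-4),\one(-2))=0$. Finally, $Z_\chi Z_{\chi^{-1}}\subset\cH^\Gamma$ is orthogonal to $F^1$, so it lies in $F^8$.
\end{proof}

\subsection{The grading and proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By specialization it suffices to treat the geometric generic fiber $Y$ of Proposition \ref{deform}. We must construct a $G$-stable grading of the $R$-algebra $\cH$ which lifts the grading of $H^*(Y)$.

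The pairing on $B^4$ is perfect, and so is the pairing between $\Psi$ and $B^5$. Define equivariant maps $\phi:V\to B^4$ and $\phi:\Psi\to B^5$ by
\[
\int yz\,\phi(x)=-\tfrac13\int xyz,\qquad\int\psi'\phi(\psi)=-\tfrac12\int\psi'\psi ,
\]
for $x,y,z\in V$ and $\psi,\psi'\in\Psi$. Put $V'=(1+\phi)V$ and $\Psi'=(1+\phi)\Psi$. Since $F^9=0$, terms containing $\phi$ twice vanish, and therefore
\begin{equation}\label{normal}
\int V'^3=0,\qquad\int\Psi'^2=0.
\end{equation}
Now define
\[
\begin{gathered}
\cH^0=R,\qquad\cH^2=V',\qquad\cH^3=\Psi',\qquad\cH^4=V'^2\oplus Z,\\
\cH^5=B^5,\qquad\cH^6=F^6\cap\ker\textstyle\int,\qquad\cH^8=F^8,
\end{gathered}
\]
and $\cH^i=0$ for all other $i$. These are $G$-stable direct summands lifting the groups $H^i(Y)$, so $\cH$ is their direct sum.

We check the products. By Proposition \ref{top}, the anti-invariant parts of $F^5$ and $F^7$ are $B^5$ and $0$. This handles all products in $\cH^\Gamma$ of degrees $5$ and $7$. Products of degree $4$ lie in $\cH^4$ by definition, those of degree $6$ lie in $\cH^6$ by (\ref{normal}), those of degree $8$ lie in $F^8$, and higher ones vanish. Products involving $Z$ are covered by Proposition \ref{twisted}. We have obtained a multiplicative Chow--K\"unneth decomposition $\h(Y)=\bigoplus\h^i$.

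The trace vanishes on $\h^i$ for $i<8$, because $\Hom(\h(Y),\one(-4))=\CH^0(Y)=\Q$. So the decomposition is self-dual, and $c_4(Y)=\Delta^*\Delta$ lies in $\cH^8$. The odd Chern classes vanish because $T_Y$ is self-dual.

It remains to treat $c_2(Y)=-\ch_2(T_Y)$. Normalize the Chern character of $-\RHom(\cE_1,\cE_2)$ on $Y\times Y$ so that its first component vanishes, and let $\lambda$ be its second component. The class $\lambda$ is invariant under $\e\times\e$. It restricts to $\ch_2(T_Y)$ on the diagonal and to $\nu_M|_Y$ on the graph of $\e$. The difference of these two classes is thus a sum of products of two anti-invariant elements of $\cH$, and lies in $F^6$. Their sum is the $\Lambda^0$-component of $\Theta$, and lies in $F^4$ by Proposition \ref{top}. Hence $c_2(Y)\in\cH^4\oplus\cH^6\oplus\cH^8$. Finally, $\CH^2(\h^6)\cong\CH^0(\h^2)=0$ and $\CH^2(\h^8)=0$. So $c_2(Y)\in\CH^2(Y)_{(0)}$.
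\end{proof}

\begin{proof}[Proof of Corollary \ref{modified}]
Again it suffices to treat the generic fiber. By Proposition \ref{twisted}, $o^*$ kills $F^1$. It also kills $Z$, since $\Hom(\one(-2),\one)=0$. So $\ker(o^*)=\bigoplus_{i\ge2}\h^i$. Up to sign, the cycle $\sum_I(-1)^{|I|}\Delta_I$ corresponds to the morphism
\[
\h(Y)^{\otimes5}\to\one(-4),\qquad x_1\otimes\dots\otimes x_5\mapsto\int\prod_j(x_j-o^*x_j).
\]
The product has degree at least $10$, so it vanishes.
\end{proof}

\end{document}
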